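\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumitem}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks,hypertexnames=false]{hyperref}

\declaretheorem[name=Theorem]{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\hh}{\hat h_f}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}

\title{The dynamical Lehmer conjecture for a positive proportion of endomorphisms of projective space}
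\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N\geqslant2$ and let $d\geqslant2$ be a prime power. We show that for a positive proportion of the degree $d$ endomorphisms $f$ of $\Pbb^N$ over $\Q$, every wandering algebraic point of degree $D$ has canonical height at least $c(f,\ve)D^{-1/N-\ve}$, for every $\ve>0$. The exponent $1/N$ is optimal, and these maps satisfy Silverman's dynamical Lehmer conjecture.
\end{abstract}

\section{Introduction}

Let $f:\Pbb^N\to\Pbb^N$ be a morphism of degree $d\geqslant2$ defined over $\Q$, and let $h$ be the absolute logarithmic Weil height. The \emph{canonical height} of $\alpha\in\Pbb^N(\Qbar)$ is
\[\hh(\alpha)=\lim_{n\to\infty}d^{-n}h(f^n(\alpha)).\]
It satisfies $\hh\circ f=d\hh$ and $\hh=h+O(1)$, and it is positive exactly when $\alpha$ is \emph{wandering}, meaning that its forward orbit is infinite. Silverman's dynamical Lehmer conjecture (see \cite[Conjecture 3.25]{Silverman} and \cite[Conjecture 15.2]{Trends}) predicts that there is some $c(f)>0$ such that
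\[\hh(\alpha)\geqslant\frac{c(f)}{D},\qquad D=[\Q(\alpha):\Q],\]
for every wandering $\alpha$. For the squaring map of $\Pbb^1$ this is Lehmer's problem. To our knowledge, the conjecture has not been proved for any map $f$. We prove it, with a stronger and essentially optimal exponent, for a positive proportion of the maps of each prime power degree in each dimension $N\geqslant2$. Here maps are ordered by the height of their projective coefficient vector, and a positive proportion means a set of positive lower density.

\begin{restatable}{theorem}{MainTheorem}\label{thm:main}
Let $N\geqslant2$ and let $d\geqslant2$ be a prime power. A positive proportion of the degree $d$ morphisms $f:\Pbb^N\to\Pbb^N$ over $\Q$ have the following property. For every $\ve>0$ there is some $c(f,\ve)>0$ such that every wandering point $\alpha\in\Pbb^N(\Qbar)$ satisfies
\[\hh(\alpha)\geqslant\frac{c(f,\ve)}{[\Q(\alpha):\Q]^{1/N+\ve}}.\]
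In particular, the dynamical Lehmer conjecture holds for these maps.
\end{restatable}

No exponent smaller than $1/N$ can work for any $f$. Indeed, an $n$th preimage of a rational wandering point $\beta$ has degree at most $d^{Nn}$ and canonical height $d^{-n}\hh(\beta)$.

The height bound comes from a congruence at the prime $p$ of which $d$ is a power. Set
\[G^\circ(x)=\left(x_0^d-x_1x_N^{d-1},\ \dots,\ x_{N-2}^d-x_{N-1}x_N^{d-1},\ x_{N-1}^d,\ x_N^d\right).\]
We call a tuple $F=(F_0,\dots,F_N)$ of degree $d$ forms over $\Q_p$ \emph{admissible} if there is a square matrix $M$ over $\Z_p$ such that $G=MF$ has coefficients in $\Z_p$ and, coefficient by coefficient,
\begin{equation}\label{eq:admissible}
G(x)\equiv G^\circ(x)\quad\text{and}\quad Mx\equiv(0,\dots,0,x_0,x_N)\pmod p.
\end{equation}
This is a $p$-adically open condition on $F$. It implies that $F$ defines a morphism, because $G^\circ$ has no nontrivial zero in characteristic $p$. The simplest example is the homogenization of
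\[(x_0,\dots,x_{N-1})\longmapsto\left(x_{N-1}^d,\ \frac{x_0^d-x_1}{p},\ \dots,\ \frac{x_{N-2}^d-x_{N-1}}{p}\right).\]
(Planar maps of this shape occur in complex dynamics as examples with a totally invariant point that is not superattracting; see \cite{FavreJonsson}.) We will deduce Theorem \ref{thm:main} from the following:

\begin{restatable}{theorem}{DenseOrbit}\label{thm:dense}
Let $f:\Pbb^N\to\Pbb^N$ be given by an admissible tuple with rational coefficients. For every $\ve>0$ there is some $c(f,\ve)>0$ such that
\[\hh(\alpha)\geqslant\frac{c(f,\ve)}{[\Q(\alpha):\Q]^{1/N+\ve}}\]
for every $\alpha\in\Pbb^N(\Qbar)$ whose forward orbit is Zariski dense.
\end{restatable}

Most earlier work concerns $N=1$. Dobrowolski \cite{Dobrowolski} proved the conjecture for power maps up to a power of $\log D$. Habegger and Schmidt \cite{HS24,HS26} obtained the bound $cD^{-2}$ for a class of postcritically finite polynomials of prime power degree. The closest result to ours is due to Mello \cite{Mello}, who proved the bound $c_1D^{-1}\exp(-c_2\sqrt{\log 3D})$ for monic integral polynomials congruent to $x^d+c$ modulo $p$. His proof uses $p$-adic clusters of conjugates when there is much ramification, and congruences that improve along the orbit otherwise. We use the same dichotomy in Section \ref{sect:bound}. In higher dimension, the exponent $1/N+\ve$ was obtained by Amoroso and David \cite{AD} for points of a torus with multiplicatively independent coordinates, and by David and Hindry \cite{DH} for the analogous points of CM abelian varieties. The associated endomorphisms of $\Pbb^N$ have periodic curves, on which the conjecture is still open. Finally, Fakhruddin \cite{FakGeneric} showed that an endomorphism with generic coefficients has no nontrivial periodic subvarieties. We need such a statement over $\Q$, and we prove it in Section \ref{sect:periodic}.

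Our results do not give the conjecture for $N=1$, or for degrees that are not prime powers. The gap between $1/N$ and $1$ is what absorbs the loss of $D^\ve$.

\subsection{Outline}

We first show that on the $p$-adic unit polydisk, an admissible map acts modulo $p$ like the one-variable Frobenius $z\mapsto z^{d^N}$, although it multiplies heights by only $d$. Equidistribution then shows that half of the conjugates of a small point stay in this polydisk for a long time. Next we use the product formula to bound the Hilbert function of a set of small points that is $p$-adically concentrated. Together with a linear version of Kneser's theorem, this shows that the $D$ conjugates of a small point impose independent conditions on forms of degree about $D^{1/N}$. We compare these two estimates to prove Theorem \ref{thm:dense}. Lastly, we construct an open set of admissible maps for which every periodic subvariety of positive dimension has a Galois conjugate through a fixed point. Hilbert's irreducibility theorem and the ramification of backward orbits then show that, for almost all of these maps, every infinite orbit is Zariski dense.

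\subsection{Notation}

The following conventions are used in every section.
\begin{enumerate}[label=(\arabic*)]
\item $p$ is a prime, $d\geqslant2$ is a power of $p$, and $Q=d^N$.
\item We fix embeddings $\Qbar\subseteq\Qbar_p\subseteq\C_p$. On $\C_p$ we normalize $|p|=1/p$ and $v(p)=1$, and $\Ocal$ is the ring of integers. Congruences between elements of $\Ocal$ are taken in $\Ocal$. We write $|t|^+=\max\{1,|t|\}$, and $\|\cdot\|$ is the maximum norm.
\item $\Tcal\subseteq\Ocal$ consists of $0$ and the roots of unity of order prime to $p$. The map $\zeta\mapsto\zeta^p$ is a bijection of $\Tcal$.
\item For $a\in\Pbb^N(\C_p)$, we let $\tilde a=(\tilde a_0,\dots,\tilde a_N)$ be the lift whose last nonzero coordinate is $1$. We put $z(a)=\tilde a_0$ and
\[B=\{a\mid\tilde a_N=1,\ \|\tilde a\|=1\},\qquad U=\{a\mid\tilde a_N=1,\ \|\tilde a\|<p\},\qquad B_m=f^{-m}(B).\]
For $a\in B$, we let $\zeta(a)$ be the element of $\Tcal$ with $|z(a)-\zeta(a)|<1$.
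\item For a finite set $A\subseteq\Pbb^N(\Qbar)$, the Hilbert function $H_A(L)$ is the rank of the map that evaluates forms of degree $L$ at the vectors $\tilde a$, $a\in A$.
\item In Sections \ref{sect:local}--\ref{sect:bound}, $F$ is an admissible tuple with rational coefficients, $M$ and $G$ are as in \eqref{eq:admissible}, and $f$ is the morphism defined by $F$. The constants $C_0,\dots,C_3$ depend only on $F$.
\end{enumerate}

\section{Non-Archimedean Dynamics of Admissible Maps}\label{sect:local}

We start by showing that an orbit which leaves $B$ or $U$ never returns to it.

\begin{lemma}\label{lem:trapping}
If $f(a)\in U$, then $\tilde a_N=1$ and
\[\|\tilde a\|^d=|z(f(a))|^+=\left(|z(a)|^+\right)^Q.\]
In particular, $f^{-1}(U)\subseteq U$ and $B_0\supseteq B_1\supseteq\cdots$. Moreover, if $[\Q_p(a):\Q_p]\leqslant Q^{m+1}$ and $f^{m+1}(a)\in U$, then $a\in B_m$.
\end{lemma}
\begin{proof}
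Let $x$ be any lift of $a$, let $x'=\widetilde{f(a)}$, and write $F(x)=\lambda x'$, so that $G(x)=\lambda Mx'$. Since $\|x'\|<p$, the vector $Mx'$ differs from $(0,\dots,0,x_0',1)$ by a vector of norm less than $1$. The reduction of $G$ has no nontrivial zero, so
\[\|x\|^d=\|G(x)\|=|\lambda|\,|x_0'|^+<p|\lambda|.\]
Hence $\|G(x)-G^\circ(x)\|<|\lambda|$, and therefore
\[\|G^\circ(x)-\lambda(0,\dots,0,x_0',1)\|<|\lambda|.\]
The last coordinate gives $|x_N|^d=|\lambda|$, so we may assume that $x_N=1$ and $|\lambda|=1$. Then $\|x\|^d=|x_0'|^+$. The other coordinates give $|x_{k+1}|^+=(|x_k|^+)^d$ for $k\leqslant N-2$ and $|x_0'|^+=(|x_{N-1}|^+)^d$. This proves the formula and the inclusions.

For the last claim, if $|z(a)|>1$ then the bound on the degree gives $|z(a)|^{Q^{m+1}}\geqslant p$, which contradicts $f^{m+1}(a)\in U$. So $|z(a)|\leqslant1$. The formula now gives $|z(f^{m+1}(a))|\leqslant1$ and $f^m(a)\in B$.
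\end{proof}

On $B_J$, we list the affine coordinates of the points $a,f(a),\dots,f^J(a)$ in a single sequence. That is, we define functions $u_i:B_J\to\Ocal$ by
\[\widetilde{f^j(a)}=(u_{jN}(a),\dots,u_{jN+N-1}(a),1),\qquad 0\leqslant j\leqslant J.\]
In particular, $u_0=z$.

\begin{lemma}\label{lem:recurrence}
There are polynomials $\phi_0,\dots,\phi_{N-1}$ over $\Z_p$ such that on $B_J$,
\begin{equation}\label{eq:recurrence}
u_{i+1}=u_i^d+p\,\phi_k(u_{jN},\dots,u_{jN+2N-1})
\end{equation}
whenever $i=jN+k$ with $0\leqslant j<J$ and $0\leqslant k<N$. Hence $u_i\equiv z^{d^i}\pmod p$ on $B_J$ for $i\leqslant NJ$. For $a\in B_J$, we have $\zeta(f^J(a))=\zeta(a)^{Q^J}$ and
\begin{equation}\label{eq:frobenius}
z(f^J(a))-\zeta(f^J(a))\equiv(z(a)-\zeta(a))^{Q^J}\pmod p.
\end{equation}
\end{lemma}
\begin{proof}
If $x$ and $x'$ are the normalized lifts of a point of $B_1$ and of its image, then
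\[G_k(x)(Mx')_N-G_N(x)(Mx')_k=0.\]
The left side is a polynomial over $\Z_p$ in the affine coordinates. By \eqref{eq:admissible}, it is congruent modulo $p$ to $x_k^d-x_{k+1}$ if $k\leqslant N-2$, and to $x_{N-1}^d-x_0'$ if $k=N-1$. This gives \eqref{eq:recurrence}. The rest follows because the $p$th power map is additive on $\Ocal/p\Ocal$.
\end{proof}

The next lemma shows that a congruence between two orbits improves away from the ends of the orbits.

\begin{lemma}\label{lem:contraction}
Let $a,b\in B_m$ satisfy $z(a)\equiv z(b)\pmod p$, and set $\delta_j=\|\widetilde{f^j(a)}-\widetilde{f^j(b)}\|$. Then
\[\delta_j\leqslant p^{-1}\max\{\delta_{j-1},\delta_j,\delta_{j+1}\}\qquad\text{for }0<j<m.\]
Consequently, $\delta_j\leqslant p^{-s}$ for all integers $s\geqslant0$ and $s\leqslant j\leqslant m-s$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:recurrence}, $u_i(a)\equiv u_i(b)\pmod p$ for $i\leqslant Nm$. Since $p\mid d$, this gives
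\[|u_i(a)^d-u_i(b)^d|\leqslant p^{-1}|u_i(a)-u_i(b)|.\]
Polynomials over $\Z_p$ do not increase distances on the unit polydisk. The first inequality therefore follows from \eqref{eq:recurrence} for $jN-1\leqslant i\leqslant jN+N-2$. The second follows by induction on $s$, starting from $\delta_j\leqslant1$.
\end{proof}

We also need to know that $N$ of the functions $u_i$ serve as coordinates on $B_J$. For a given $J\geqslant1$, set
\[y_0=z,\qquad y_k=u_{NJ+k}\quad(1\leqslant k\leqslant N-1).\]

\begin{lemma}\label{lem:coordinates}
Let $0\leqslant j\leqslant J$ and $T\geqslant1$. Then $\|F^j(\tilde a)\|=1$ for all $a\in B_J$, and each coordinate of $a\mapsto F^j(\tilde a)$ is congruent modulo $p^T$ on $B_J$ to a polynomial in $y_0,\dots,y_{N-1}$ over $\Z_p$.
\end{lemma}
\begin{proof}
Let $R$ be the $\Z_p$-algebra of functions on $B_J$ generated by all of the $u_i$, and let $S$ be the subalgebra generated by the $y_k$. Equation \eqref{eq:recurrence} shows that $u_i-y_0^{d^i}\in pR$ for $i\leqslant NJ$. Thus $R=S+pR$, and so $R=S+p^TR$.

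For $a\in B_1$, with $x=\tilde a$ and $x'=\widetilde{f(a)}$, we have $F(x)=\lambda(a)x'$, where $\lambda(a)=G_N(x)/(Mx')_N$. The numerator and denominator both lie in $1+p\Z_p[x,x']$. So $|\lambda|=1$, and a geometric series shows that $\lambda\circ f^i$ is congruent modulo $p^T$ to an element of $R$ for $i<J$. The lemma follows, since $F^j(\tilde a)$ is $\widetilde{f^j(a)}$ multiplied by powers of the $\lambda(f^i(a))$ with $i<j$.
\end{proof}

\section{Conjugates of Points of Small Height}\label{sect:equidistribution}

We use the following case of Yuan's equidistribution theorem \cite[Section 3]{Yuan}. Suppose that $\beta_n\in\Pbb^N(\Qbar)$, that $\hh(\beta_n)\to0$, and that each proper subvariety contains $\beta_n$ for only finitely many $n$. Then the uniform probability measures on the Galois orbits of the $\beta_n$ converge weakly, on the Berkovich projective space over $\C_p$, to the canonical measure $\mu$ of $f$. By its construction (see \cite{CL}), $\mu$ is a weak limit of probability measures supported on iterated preimages of the Gauss point.

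\begin{proposition}\label{prop:half}
There is some $0<\eta\leqslant1$ such that if $\beta\in\Pbb^N(\Qbar)$ has a Zariski dense orbit and $\hh(\beta)\leqslant\eta$, then at least half of the Galois conjugates of $\beta$ lie in $U$.
\end{proposition}
\begin{proof}
The proof that $f^{-1}(B)\subseteq B$ works over every complete extension of $\C_p$. So the iterated preimages of the Gauss point lie in the closed Berkovich unit polydisk. Hence $\mu$ gives mass $1$ to the open Berkovich polydisk of radius $p$.

Let $S_\eta$ be the set of algebraic points of canonical height at most $\eta$ with fewer than half of their conjugates in $U$. The Zariski closures of the $S_\eta$ decrease with $\eta$, so they equal a fixed closed set $Z$ for all small $\eta$. If $Z=\Pbb^N$, we could enumerate the hypersurfaces over $\Qbar$ and choose $\beta_n\in S_{1/n}$ outside the first $n$ of them, contradicting Yuan's theorem. So $Z\neq\Pbb^N$.

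The map $f$ sends the Galois orbit of $\beta$ onto that of $f(\beta)$ with fibers of equal size, and $f^{-1}(U)\subseteq U$. Therefore $f(S_{\eta/d})\subseteq S_\eta$, which gives $f(Z)\subseteq Z$. Thus no point of $Z$ has a Zariski dense orbit.
\end{proof}

\section{Establishing Bounds for Hilbert Functions}\label{sect:hilbert}

Our upper bound applies the product formula to a determinant of forms built from the iterates of $F$. Such determinants were used by Baker \cite{Baker} on $\Pbb^1$ and by Looper \cite{Looper} in higher dimension.

\begin{proposition}\label{prop:determinant}
There is an integer $C_1\geqslant1$ with the following property. Let $J\geqslant1$ and $T\geqslant C_1J$ be integers. Let $A\subseteq\Pbb^N(\Qbar)$ be a nonempty finite Galois stable set on which $\hh\leqslant d^{-J}$, and let $E\subseteq A\cap B_J$ contain at least a quarter of each Galois orbit in $A$. Suppose that there are $n$ functions $E\to\Ocal$ such that every polynomial in $y_0,\dots,y_{N-1}$ over $\Ocal$ is congruent modulo $p^T$ on $E$ to an $\Ocal$-linear combination of them. Then $H_A(d^J)\leqslant8n$.
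\end{proposition}
\begin{proof}
Extend each place $w$ of $\Q$ to $\Qbar$, using our fixed embedding when $w=p$. By the Nullstellensatz, there are constants $c_w\geqslant0$, almost all zero, such that $\|F(x)\|_w\geqslant e^{-c_w}\|x\|_w^d$. Iterating gives
\[\log\|F^j(x)\|_w\leqslant d^{j-J}\log\|F^J(x)\|_w+c_w\qquad(0\leqslant j<J).\]
Put $s_0=(N+1)(d-1)$. By Lemma \ref{lem:spanning}, the forms of degree $d^J$ are spanned by products $\Phi=\prod_{j=0}^J\mfrak_j\circ F^j$, where the $\mfrak_j$ are monomials of degree at most $s_0$ and $\sum_j d^j\deg\mfrak_j=d^J$. Each such product satisfies
\begin{equation}\label{eq:entry}
|\Phi(x)|_w\leqslant e^{s_0Jc_w}\|F^J(x)\|_w.
\end{equation}
Let $H=H_A(d^J)$. Choose such products $\Phi_1,\dots,\Phi_H$ and points $a_1,\dots,a_H\in A$ for which $\Delta=\det(\Phi_k(\widetilde{a_i}))_{i,k}$ is nonzero. Let $\Gamma$ be the Galois group of a finite Galois extension of $\Q$ over which all points of $A$ are defined. For $\tau\in\Gamma$, the number $\tau\Delta$ is the same determinant formed with the points $\tau a_i$. So \eqref{eq:entry} gives
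\begin{equation}\label{eq:hadamard}
\log|\tau\Delta|_w\leqslant\sum_{i=1}^H\log\|F^J(\widetilde{\tau a_i})\|_w+Hs_0Jc_w
\end{equation}
for finite $w$, and the same holds for $w=\infty$ after adding $H\log H$ to the right side.

We can do better at $w=p$. Let $e_\tau$ be the number of $i$ with $\tau a_i\in E$, and consider an $e_\tau\times e_\tau$ minor taken from those rows. By Lemma \ref{lem:coordinates} and our hypothesis, each of its columns is an $\Ocal$-linear combination of $n$ fixed integral vectors, plus $p^T$ times an integral vector. By multilinearity, the minor has absolute value at most $p^{-T(e_\tau-n)}$. Also, $\|F^J(\widetilde{\tau a_i})\|_p=1$ for these rows. Laplace expansion therefore shows that we may subtract $T(e_\tau-n)\log p$ from the right side of \eqref{eq:hadamard} when $w=p$.

The average of $e_\tau$ over $\Gamma$ is at least $H/4$. Averaging over $\tau$, summing over $w$, and using the product formula, we get
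\[T\left(\frac H4-n\right)\log p\leqslant\sum_{i=1}^Hh(f^J(a_i))+Hs_0J\sum_wc_w+H\log H.\]
Since $\hh(f^J(a_i))\leqslant1$ and $H\leqslant(d^J+1)^N$, the right side is at most $C_0JH$. Taking $C_1\geqslant8C_0/\log p$ gives $H/4-n\leqslant H/8$.
\end{proof}

In particular, a single congruence for the first coordinate is enough to bound the Hilbert function.

\begin{lemma}\label{lem:one-congruence}
Let $J\geqslant1$, let $Y$ be a Galois orbit on which $\hh\leqslant d^{-J}$, and let $E\subseteq Y\cap B_{J+1}$ satisfy $\#E\geqslant\#Y/4$. Suppose that $P(z)\equiv0\pmod p$ on $E$ for some monic $P\in\Ocal[X]$. Then
\[H_Y(d^J)\leqslant C_2J^N\deg P,\qquad\text{where }C_2=8C_1^N.\]
\end{lemma}
\begin{proof}
Set $w_0=P(y_0)$ and $w_k=y_k-y_0^{d^{NJ+k}}$ for $1\leqslant k<N$. By the hypothesis and Lemma \ref{lem:recurrence}, each $w_k$ is divisible by $p$ on $E$. The polynomials in the $y_k$ are spanned over $\Ocal$ by the products $y_0^iw_0^{e_0}\cdots w_{N-1}^{e_{N-1}}$ with $0\leqslant i<\deg P$. Such a product vanishes modulo $p^T$ on $E$ if some $e_k\geqslant T$. So Proposition \ref{prop:determinant} applies with $T=C_1J$ and $n=T^N\deg P$.
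\end{proof}

We now turn this upper bound into a lower bound. If the Hilbert function is small in one degree, then there is a congruence of small degree, and so the Hilbert function stays small. For a Galois orbit, this can only happen if it has reached its maximum.

\begin{proposition}\label{prop:independent}
Let $J\geqslant1$, and let $Y$ be a Galois orbit of size $D$ on which $\hh\leqslant d^{-J}$. Suppose that at least a quarter of $Y$ lies in $B_{J+1}$ and that $d^J\geqslant C_3J^ND^{1/N}$, where $C_3=3NdC_2$. Then $H_Y(d^J)=D$.
\end{proposition}
\begin{proof}
Let $E=Y\cap B_{J+1}$ and let $I\geqslant1$ be the least integer with $Q^I>D$. Then $d^I\leqslant dD^{1/N}$, so $I\leqslant J$. For an integer $0\leqslant r<Q^I$ with base $d$ digits $r_0,\dots,r_{NI-1}$, define
\[\Psi_r=\prod_{j=0}^{I-1}\left(\prod_{k=0}^{N-1}x_k^{r_{jN+k}}x_N^{d-1-r_{jN+k}}\right)\circ F^j.\]
These forms are defined over $\Q$ and all have degree $L=N(d^I-1)$. For $a\in E$ we have $\Psi_0(\tilde a)\neq0$, and Lemma \ref{lem:recurrence} gives
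\[\frac{\Psi_r(\tilde a)}{\Psi_0(\tilde a)}=\prod_{i<NI}u_i(a)^{r_i}\equiv z(a)^r\pmod p.\]
Let $n=H_Y(L)$, so $1\leqslant n\leqslant D<Q^I$. Since $Y$ is Galois stable, some combination $\sum_{r=0}^nb_r\Psi_r$ with coprime integer coefficients vanishes on $Y$. Hence $\sum_r b_rz^r\equiv0\pmod p$ on $E$. After discarding the coefficients divisible by $p$ and dividing by the leading coefficient, we can apply Lemma \ref{lem:one-congruence} to get
\[H_Y(d^J)\leqslant C_2J^Nn.\]
On the other hand, $k=3C_2J^N$ satisfies $kL\leqslant d^J$. So Lemma \ref{lem:kneser} gives
\[H_Y(d^J)\geqslant\min\left\{D,\tfrac32C_2J^Nn\right\}.\]
The two bounds are compatible only if $H_Y(d^J)=D$.
\end{proof}

\section{The Height Bound for Zariski Dense Orbits}\label{sect:bound}

We now have what we need to prove Theorem \ref{thm:dense}. If a small point is highly ramified above $p$, then its degree must drop by a factor of nearly $Q$ at each step of its orbit, and we can replace it by an iterate. Otherwise, the conjugates of many different iterates lie in the same few small polydisks.

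\DenseOrbit*
\begin{proof}
Let $\theta=1/N+\ve$, and suppose that the theorem is false. For $0<c\leqslant1$, choose a point $\alpha$ of least degree among the points with Zariski dense orbit that satisfy $[\Q(\alpha):\Q]^\theta\hh(\alpha)\leqslant c$, and let $D$ be its degree. By Northcott's theorem, $D\to\infty$ as $c\to0$. We may therefore assume that $D$ is sufficiently large in terms of $F$ and $\ve$.

Let $Y_j$ be the Galois orbit of $f^j(\alpha)$ and let $D_j=\#Y_j$. Then
\begin{equation}\label{eq:minimal}
D_j\geqslant Dd^{-j/\theta}\qquad\text{for all }j\geqslant0,
\end{equation}
since otherwise $f^j(\alpha)$ would satisfy the same conditions as $\alpha$ and have smaller degree. Set
\[s=\left\lfloor\frac{\ve\log_dD}{10}\right\rfloor,\qquad J=\left\lceil\frac{\log_dD}{N}\right\rceil+2s,\qquad m=J+4s.\]
As $D\to\infty$, we have $s\to\infty$, while $J/s$ stays bounded. Moreover,
\[\hh(f^{m+1}(\alpha))\leqslant d^{m+1}D^{-\theta}\leqslant d^2D^{-2\ve/5}\leqslant\eta\]
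and $D\leqslant Q^{m+1}$. By Proposition \ref{prop:half} and Lemma \ref{lem:trapping}, at least half of $Y_0$ lies in $B_m$. So for $j\leqslant3s$, at least half of $Y_j$ lies in $B_{J+s}$, and $\hh\leqslant d^{-J}$ on $Y_j$. Since $d^{J-s}\geqslant d^sD^{1/N}\geqslant C_3J^ND_j^{1/N}$, Proposition \ref{prop:independent} applies with $J-s$ in place of $J$ and gives
\begin{equation}\label{eq:independent}
H_{Y_j}(d^{J-s})=D_j\qquad\text{for }0\leqslant j\leqslant3s.
\end{equation}

For $a\in Y_0\cap B_m$, let $e(a)$ be the ramification index of $\Q_p(a)/\Q_p$. We have $\zeta(a)\in\Q_p(a)$, so
\begin{equation}\label{eq:uniformizer}
v(z(a)-\zeta(a))\geqslant1/e(a).
\end{equation}
At least one of the following two cases occurs.

\underline{Case 1}: The set $E_1=\{a\in Y_0\cap B_m\mid e(a)>Q^s\}$ has at least $D/4$ elements. For $\zeta\in\zeta(E_1)$, let $n_\zeta$ be the number of $a\in E_1$ with $\zeta(a)=\zeta$. The orbit of such a point $a$ under the inertia group of $\Q_p$ consists of $e(a)$ points of $E_1$ with the same value of $\zeta$. Thus $n_\zeta\geqslant e(a)>Q^s$. By \eqref{eq:frobenius} and \eqref{eq:uniformizer},
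\[v\left(z(f^s(a))-\zeta^{Q^s}\right)\geqslant Q^s/n_\zeta.\]
Hence the polynomial
\[P(X)=\prod_{\zeta\in\zeta(E_1)}\left(X-\zeta^{Q^s}\right)^{\lceil n_\zeta/Q^s\rceil}\]
has degree at most $2D/Q^s$ and satisfies $P(z)\equiv0\pmod p$ on $f^s(E_1)$. This set lies in $B_{J+1}$ and contains at least a quarter of $Y_s$. Combining \eqref{eq:minimal}, \eqref{eq:independent}, and Lemma \ref{lem:one-congruence}, we get
\[Dd^{-s/\theta}\leqslant D_s=H_{Y_s}(d^J)\leqslant2C_2J^NDd^{-Ns}.\]
This is impossible for large $D$, because $1/\theta<N$ and $J=O(s)$.

\underline{Case 2}: The set $E_2=\{a\in Y_0\cap B_m\mid e(a)\leqslant Q^s\}$ has at least $D/4$ elements. Let $\Zcal=\zeta(E_2)$. Since $E_2$ is stable under $\Gal(\Qbar_p/\Q_p)$, the map $\zeta\mapsto\zeta^p$ permutes $\Zcal$. So Lemma \ref{lem:recurrence} gives $\zeta(f^j(E_2))=\Zcal$ for $j\leqslant m$, and in particular $D_j\geqslant\#\Zcal$. Set
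\[A=\bigcup_{2s\leqslant j<3s}Y_j,\qquad E=\bigcup_{2s\leqslant j<3s}f^j(E_2).\]
Then $E\subseteq B_J$ contains at least a quarter of each Galois orbit in $A$. The $Y_j$ are disjoint, since their canonical heights differ. As $s(d^{J-s}+1)\leqslant d^J$, equation \eqref{eq:independent} and Lemma \ref{lem:union} show that
\begin{equation}\label{eq:large}
H_A(d^J)=\#A\geqslant s\,\#\Zcal.
\end{equation}

Partition $E$ into $\#\Zcal$ classes according to the value of $\zeta$. Each point of $E$ has the form $f^s(b)$, where $b\in f^i(E_2)$ for some $s\leqslant i<2s$. Here $b\in B_{J+2s}$, and $z(b)\equiv\zeta(b)\pmod p$ by \eqref{eq:frobenius} and \eqref{eq:uniformizer}. If two such points $f^s(b)$ and $f^s(b')$ are in the same class, then $\zeta(b)=\zeta(b')$, so $z(b)\equiv z(b')\pmod p$. Lemma \ref{lem:contraction}, at the times $s$ and $J+s$, now shows that each of $y_0,\dots,y_{N-1}$ is constant modulo $p^s$ on each class.

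Let $r=\lceil C_1J/s\rceil$, which is bounded as $D\to\infty$. For each class, choose a point $a$ in it, and consider the functions
\[\prod_{k=0}^{N-1}(y_k-y_k(a))^{e_k},\qquad0\leqslant e_k<r,\]
on that class, extended by zero to $E$. By Taylor expansion, these $r^N\#\Zcal$ functions satisfy the hypothesis of Proposition \ref{prop:determinant} with $T=rs$. Thus $H_A(d^J)\leqslant8r^N\#\Zcal$. With \eqref{eq:large}, this gives $s\leqslant8r^N$, which is also impossible for large $D$.
\end{proof}

\section{Ruling Out Periodic Subvarieties}\label{sect:periodic}

To pass from Theorem \ref{thm:dense} to Theorem \ref{thm:main}, we need admissible maps with no proper periodic subvarieties of positive dimension. We first treat subvarieties that meet $B$. The mechanism is that taking preimages under an inseparable reduction divides valuations of differences by a power of $p$. Feiner \cite{Feiner} uses this to prove infinite wild ramification for polynomials in one variable.

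\begin{proposition}\label{prop:meets-B}
Let $f$ be given by an admissible tuple, and let $Z\subseteq\Pbb^N$ be an irreducible periodic subvariety over $\Qbar_p$ of dimension $g\geqslant1$. If $Z(\Qbar_p)$ meets $B$, then $Z=\Pbb^N$.
\end{proposition}
\begin{proof}
Suppose that $f^r(Z)=Z$. The map $f^r:Z\to Z$ is finite of degree $d^{rg}\geqslant2$. The set $Z(\Qbar_p)\cap B$ is nonempty and $p$-adically open in $Z(\Qbar_p)$, so it is Zariski dense in $Z$. It therefore contains a point $b$ with two distinct preimages in $Z$ under $f^r$. We obtain two distinct backward orbits $(a_j)_{j\leqslant0}$ and $(a_j')_{j\leqslant0}$ of $f$, with $a_0=a_0'=b$, whose terms lie in $Z$ whenever $r\mid j$. All of their terms lie in $B$ by Lemma \ref{lem:trapping}, and $\zeta(a_j)=\zeta(a_j')$ by Lemma \ref{lem:recurrence}.

Suppose that $z\equiv\zeta\pmod p$ at every term of both orbits. Then Lemma \ref{lem:contraction} applies to the distances $\delta_j$ between the two orbits. As $\delta_0=0$, it gives $\sup_j\delta_j\leqslant p^{-1}\sup_j\delta_j$, so the orbits coincide, which is false. We may thus assume that $0<v(z(a_i)-\zeta(a_i))<1$ for some $i\leqslant0$. By \eqref{eq:frobenius},
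\[v(z(a_j)-\zeta(a_j))=Q^{j-i}\,v(z(a_i)-\zeta(a_i))\qquad\text{for }j\leqslant i.\]
So for large $n$, the ramification index of $\Q_p(a_{-rn})/\Q_p$ is at least $Q^{i+rn}$.

On the other hand, choose $g$ hyperplanes through $b$ that cut $Z$ in a finite set. Pulling them back and using B\'ezout's theorem shows that $Z\cap f^{-rn}(b)$ has at most $d^{grn}\deg Z$ points. This set is defined over a finite extension of $\Q_p$ independent of $n$, so $[\Q_p(a_{-rn}):\Q_p]=O(d^{grn})$. Hence $g=N$.
\end{proof}

\subsection{Parametrizing the Periodic Points}

The periodic points of a lift of Frobenius are canonical lifts of points over $\overline{\mathbb F}_p$ (see \cite{Xie}). We will construct admissible maps whose periodic points form finitely many one-parameter families of this kind.

Let $\Rcal$ be the $p$-adic completion of $\Z_p[t^{1/p^\infty}]$, and let $\Acal=\Rcal[1/p]$, a Banach algebra over $\Q_p$. Let $\sigma$ be the isometric automorphism of $\Acal$ with $\sigma(t^r)=t^{dr}$. For $\zeta\in\Tcal$, we evaluate $\gamma\in\Acal$ at $\zeta$ by sending $t^{1/p^n}$ to the $p^n$th root of $\zeta$ in $\Tcal$. Evaluation does not increase norms, and $(\sigma\gamma)(\zeta)=\gamma(\zeta^d)$. A nonzero $\gamma$ has only finitely many zeros in $\Tcal$, since after scaling, its reduction modulo $p$ is a nonzero polynomial in some $t^{1/p^n}$.

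In this subsection we allow any $N\geqslant0$. Let $F$ be a tuple of $N+1$ forms of degree $d$ in $N+1$ variables over $\Q_p$, with Jacobian matrix $F'$. A \emph{frame} for $F$ is a list $\gamma_0,\dots,\gamma_N\in\Acal^{N+1}$ such that:
\begin{enumerate}[label=(\alph*)]
\item $F(\gamma_j)=\sigma^j\gamma_j$ for each $j$;
\item the map $\xi\mapsto F'(\gamma_j)\xi-\sigma^j\xi$ is a bijection of $\Acal^{N+1}$ for each $j$;
\item the family consisting of $\gamma_0(0)$ and the $\gamma_j(\zeta)$, for $1\leqslant j\leqslant N$ and $\zeta\in\Tcal$, is uniformly separated. That is, there is some $\delta>0$ such that $\|w\|\geqslant\delta$ for every member $w$, and $\|w\wedge w'\|\geqslant\delta$ for any two members with different indices.
\end{enumerate}
Having a frame is invariant under conjugation of $F$ by $\GL_{N+1}(\Q_p)$. It is also an open condition on $F$. Indeed, the operators in (b) have bounded inverses by the open mapping theorem. So the implicit function theorem for Banach spaces over $\Q_p$ gives nearby solutions of (a) for all nearby $F$, and both (b) and (c) persist under small perturbations.

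Admissibility supplies the last member of a frame.

\begin{lemma}\label{lem:top-curve}
Let $N\geqslant1$ and let $F$ be admissible. Then there is some $\gamma\in\Rcal^{N+1}$, congruent to $(t,t^d,\dots,t^{d^{N-1}},1)$ modulo $p$, that satisfies \textup{(a)} and \textup{(b)} with $j=N$. In particular, $f$ has a fixed point in $B$.
\end{lemma}
\begin{proof}
The components of $G$ are linearly independent, so $M$ is invertible, and (a) is equivalent to $G(\gamma)-M\sigma^N\gamma=0$. The given vector solves this equation modulo $p$, since both terms reduce to $(0,\dots,0,t^Q,1)$. The linearization at this vector is congruent modulo $p$ to
\[\xi\longmapsto\left(t^d\xi_N-\xi_1,\ \dots,\ t^{d^{N-1}}\xi_N-\xi_{N-1},\ -\sigma^N\xi_0,\ -\sigma^N\xi_N\right),\]
which is a bijection of $(\Rcal/p\Rcal)^{N+1}$. Successive approximation gives an exact solution $\gamma$. The linearization at $\gamma$ is bijective modulo $p$, so it is bijective on $\Rcal^{N+1}$ and on $\Acal^{N+1}$. Finally, $\gamma(0)$ represents a fixed point in $B$.
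\end{proof}

\begin{proposition}\label{prop:frame}
For every $N\geqslant1$, there is an admissible tuple that has a frame.
\end{proposition}
\begin{proof}
Call a tuple $G$ of degree $d$ forms \emph{triangular} if $G_k-x_k^d$ lies in the ideal generated by the $x_i$ with $i>k$, for every $k$. We show by induction on $N\geqslant0$ that there is a tuple $F=M^{-1}G$ with a frame, where $G$ is triangular, $M\in\GL_{N+1}(\Q_p)$, and the entry $M_{N,0}$ is a nonzero $(d-1)$th power in $\Q_p$. For $N\geqslant1$, the construction will also satisfy \eqref{eq:admissible}. When $N=0$, take $G=x_0^d$, $M=1$, and $\gamma_0=1$.

Suppose that we have such a tuple $F=M^{-1}G$ in the variables $x_0,\dots,x_{N-1}$. We first rescale it. For nonzero $\tau\in p\Z_p$, let $\Lambda$ be the diagonal matrix with entries $\tau,\tau^d,\dots,\tau^{d^{N-1}}$, and set
\[c=\frac{\tau^{Q-1}}{M_{N-1,0}},\qquad G^\tau(x)=\Lambda^{-d}G(\Lambda x),\qquad M^\tau=c\Lambda^{-d}M\Lambda.\]
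We can write $c=\kappa^{d-1}$ with $\kappa\in\Q_p$. Then
\[F^\tau(x):=(M^\tau)^{-1}G^\tau(x)=\kappa\Lambda^{-1}F(\kappa^{-1}\Lambda x)\]
is conjugate to $F$, so it has a frame $\gamma_0,\dots,\gamma_{N-1}$.

Give $x_i$ the weight $d^i$. Every monomial of $G_k-x_k^d$ has weight greater than $d^{k+1}$, so $G_k^\tau\to x_k^d$ as $\tau\to0$. Also,
\[M^\tau_{k,i}=\frac{M_{k,i}}{M_{N-1,0}}\,\tau^{(Q-d^{k+1})+(d^i-1)}\]
equals $1$ if $(k,i)=(N-1,0)$ and tends to $0$ otherwise. Fix $\tau$ so small that $G^\tau_k\equiv x_k^d$ and $M^\tau x\equiv(0,\dots,0,x_0)$ modulo $p$.

Now add a variable $x_N$, and set
\[\widehat G=\left(G^\tau_0-x_1x_N^{d-1},\ \dots,\ G^\tau_{N-2}-x_{N-1}x_N^{d-1},\ x_{N-1}^d,\ x_N^d\right),\qquad\widehat M=\begin{pmatrix}M^\tau&0\\0&1\end{pmatrix}.\]
Then $\widehat G$ is triangular and $\widehat F=\widehat M^{-1}\widehat G$ is admissible. We have $\widehat F(x,0)=(F^\tau(x),0)$, so the vectors $(\gamma_j,0)$ satisfy (a). Since $\widehat F_N=x_N^d$, the operator in (b) at $(\gamma_j,0)$ is block triangular. Its diagonal blocks are the corresponding operator for $F^\tau$ and $-\sigma^j$, so it is bijective.

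Take the vector $\gamma$ of Lemma \ref{lem:top-curve} as the last member of the frame. Its values $\gamma(\zeta)$ are integral, have last coordinate a unit, and have pairwise distinct reductions in projective space. The values of the other members have last coordinate $0$. So (c) holds, and $\widehat F$ has a frame. Finally, replace the entry $\widehat M_{N,0}=0$ by $p^{(d-1)n}$ for a large $n$. This preserves \eqref{eq:admissible} and, by openness, the existence of a frame.
\end{proof}

\subsection{Passing Through a Fixed Point}

A frame forces a periodic subvariety, or one of its conjugates, to contain a fixed point. The Galois action can then move that fixed point into $B$.

\begin{proposition}\label{prop:all-dense}
Let $f$ be given by an admissible tuple with rational coefficients that has a frame. Suppose that $\Gal(\Qbar/\Q)$ acts transitively on the fixed points of $f$. Then every wandering point in $\Pbb^N(\Qbar)$ has a Zariski dense orbit.
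\end{proposition}
\begin{proof}
By (a), $f$ sends the point $[\gamma_j(\zeta)]$ to $[\gamma_j(\zeta^{d^j})]$. For $j\geqslant1$, the equation $\zeta^{d^{jn}}=\zeta$ has $d^{jn}$ solutions in $\Tcal$. So by (c), the frame provides $1+d^n+\dots+d^{Nn}$ distinct fixed points of $f^n$. This is the total number of fixed points of $f^n$, counted with multiplicity \cite[Section 3]{FS}. Hence every periodic point of $f$ is represented by a member of the family in (c).

Let $Z$ be an irreducible periodic subvariety over $\Qbar$ of positive dimension. The periodic points of a polarized endomorphism of a projective variety are Zariski dense \cite[Theorem 5.1]{FakQuestions}, so $Z$ contains infinitely many periodic points. Thus there is some $j\geqslant1$ such that $[\gamma_j(\zeta)]\in Z$ for infinitely many $\zeta$.

Let $Z^*$ be the union of the Galois conjugates of $Z$. If $\Phi$ is a form over $\Q$ that vanishes on $Z^*$, then $\Phi(\gamma_j)\in\Acal$ has infinitely many zeros in $\Tcal$, so it is zero. Hence $Z^*$ contains the fixed point $[\gamma_j(0)]$. By transitivity, it contains every fixed point, including the one in $B$ given by Lemma \ref{lem:top-curve}. Applying Proposition \ref{prop:meets-B} to a conjugate of $Z$ gives $Z=\Pbb^N$.

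Now let $X$ be the Zariski closure of an infinite orbit. Then $\dim X\geqslant1$ and $f(X)\subseteq X$. Since $f$ is finite, it maps the finite set of components of $X$ of maximal dimension to itself. One of these components is therefore periodic, so $X=\Pbb^N$.
\end{proof}

\section{Proof of the Main Theorem}

It remains to check that a positive proportion of maps satisfy the hypotheses of Proposition \ref{prop:all-dense}.

\MainTheorem*
\begin{proof}
Let $V$ be the space of $(N+1)$-tuples of forms of degree $d$. By Proposition \ref{prop:frame}, the admissible tuples with a frame form a nonempty open subset $\Omega$ of $V(\Q_p)$. Its image in $\Pbb(V)(\Q_p)$ contains a congruence class modulo a power of $p$, so it contains a positive proportion of $\Pbb(V)(\Q)$. Since $\Omega$ is open and $\Q$ is dense in $\Q_p$, each rational point of this image is represented by a tuple in $\Omega$ with rational coefficients.

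Consider the variety of pairs $(f,x)$, where $f$ is a degree $d$ morphism and $f(x)=x$. For fixed $x$, the condition $F(x)\wedge x=0$ imposes $N$ independent linear conditions on $F$. So this variety is an open subset of a projective bundle over $\Pbb^N$, and it is geometrically irreducible. It is finite and surjective over the space of morphisms. By Hilbert's irreducibility theorem, the fixed points of $f$ form a single Galois orbit for all $f$ outside a thin subset of $\Pbb(V)(\Q)$, and thin subsets have density zero \cite[Chapters 9 and 13]{Serre}.

Thus a positive proportion of maps satisfy the hypotheses of Proposition \ref{prop:all-dense}. For these maps, Theorem \ref{thm:dense} applies to every wandering point. Since $N\geqslant2$, we may take $\ve=1-1/N$, which gives the dynamical Lehmer conjecture.
\end{proof}

\appendix
\section{Appendix}

\subsection{Forms Adapted to Iteration}

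The following spanning set is used in Proposition \ref{prop:determinant}. It is a variant of the bases in \cite{Looper}.

\begin{lemma}\label{lem:spanning}
Let $F_0,\dots,F_N\in\Q[x_0,\dots,x_N]$ be forms of degree $d\geqslant2$ with no nontrivial common zero. The forms of degree $d^J$ are spanned by the products $\prod_{j=0}^J\mfrak_j\circ F^j$, where the $\mfrak_j$ are monomials of degree at most $s_0=(N+1)(d-1)$ and $\sum_jd^j\deg\mfrak_j=d^J$.
\end{lemma}
\begin{proof}
The $F_k$ form a regular sequence, so $\Q[x]/(F_0,\dots,F_N)$ vanishes in degrees greater than $s_0$. By induction on the degree, $\Q[x]$ is generated as a module over $\Q[F_0,\dots,F_N]$ by the monomials of degree at most $s_0$. Thus a form of degree $L$ is a sum of products $\mfrak_0\cdot(\Phi\circ F)$ with $\deg\mfrak_0\leqslant s_0$ and $\deg\mfrak_0+d\deg\Phi=L$. Start with $L=d^J$ and apply this $J$ times. The remaining forms $\Phi$ have degree at most $1$.
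\end{proof}

\subsection{Two Lemmas About Hilbert Functions}

We use the linear Kneser theorem of Hou, Leung, and Xiang \cite{HLX}. If $W_1$ and $W_2$ are nonzero $\Q$-subspaces of a number field $K$, and $W_1W_2$ is the span of their products, then
\[\dim W_1W_2\geqslant\dim W_1+\dim W_2-\dim K_0,\]
where $K_0$ is the subfield $\{x\in K\mid xW_1W_2\subseteq W_1W_2\}$ and all dimensions are over $\Q$.

\begin{lemma}\label{lem:kneser}
If $Y\subseteq\Pbb^N(\Qbar)$ is a Galois orbit and $k,L\geqslant1$, then $H_Y(kL)\geqslant\min\{\#Y,\,kH_Y(L)/2\}$.
\end{lemma}
\begin{proof}
Let $\beta\in Y$, let $K=\Q(\beta)$, and let $W\subseteq K$ be the space of values at $\tilde\beta$ of the forms of degree $L$ over $\Q$. Then $1\in W$, the space $W$ generates $K$ as a field, and $H_Y(kL)=\dim W^k$.

Suppose that $W^{k+1}\neq K$, and let $K_0$ be the stabilizer of $W^{k+1}$. Then $K_0\neq K$, so $W\not\subseteq K_0$. Hence $WK_0$ has dimension at least $2$ over $K_0$. Applying the linear Kneser theorem to $W^k$ and $WK_0$, whose product is $W^{k+1}$, gives
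\[\dim W^{k+1}\geqslant\dim W^k+\tfrac12\dim WK_0\geqslant\dim W^k+\tfrac12\dim W.\]
The lemma follows by induction on $k$.
\end{proof}

\begin{lemma}\label{lem:union}
Let $Y_1,\dots,Y_s\subseteq\Pbb^N(\Qbar)$ be disjoint finite sets with $H_{Y_i}(L)=\#Y_i$ for all $i$, and let $A$ be their union. Then $H_A(L')=\#A$ for all $L'\geqslant s(L+1)$.
\end{lemma}
\begin{proof}
The Hilbert function of a finite set increases strictly until it reaches the size of the set. To see this, choose an affine chart containing the set. If the polynomials of degree at most $n$ and those of degree at most $n+1$ give the same space of functions on it, then that space is closed under multiplication by the coordinates, so it contains every function.

It follows that for any $a\in A$, the set $Y_i\cup\{a\}$ imposes independent conditions on forms of degree $L+1$. So there is a form of degree $L+1$ that vanishes on $Y_i\setminus\{a\}$ but not at $a$. Multiply these forms over all $i$, and then by a power of a linear form that is nonzero at $a$. The result is a form of degree $L'$ that vanishes on $A\setminus\{a\}$ but not at $a$.
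\end{proof}

\end{document}
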